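\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\low}{\mathrm{low}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Kernels of type $F_n$ in hyperbolic groups]{Kernels of type $F_n$ of homomorphisms from hyperbolic groups onto groups of type $F_{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 1$ and every group $Q$ of type $F_{n+1}$ we construct a cubulated hyperbolic group $G$ and a surjection $G\to Q$ whose kernel is of type $F_n$. The hypothesis on $Q$ is necessary. If $Q$ is infinite, then our kernel is not of type $F_{n+1}$. In particular, there is a Rips construction with finitely presented kernel for all groups of type $F_3$.
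\end{abstract}

\maketitle

\section{Introduction}

A group is of \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton. For $n=1$ this says that it is finitely generated, and for $n=2$ that it is finitely presented. Type $F_n$ implies the homological property $FP_n(\Q)$, which in turn forces the rational homology to be finite-dimensional in degrees at most $n$.

Hyperbolic groups have all of these properties, but their subgroups need not. Rips \cite{Rips} proved that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup, and so obtained subgroups of type $F_1$ and not $F_2$. Brady \cite{Brady} found a subgroup of type $F_2$ and not $F_3$. Further such examples are due to Lodha \cite{Lodha}, to Kropholler \cite{Kro} and to Italiano, Migliorini and Ng \cite{IMN}, who construct finitely presented kernels of maps onto $\Z$ in every cohomological dimension $\geq 3$. Llosa Isenrich, Martelli and Py \cite{LMP} separated $F_3$ from $F_4$. Llosa Isenrich and Py \cite{LP1} then separated $F_n$ from $F_{n+1}$ for all $n$, using maps from complex hyperbolic lattices onto $\Z$.

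One would like to combine these two lines of work and determine the quotients of hyperbolic groups by normal subgroups of type $F_n$. For $n\geq 2$ Rips' groups are of no use here: they have cohomological dimension two, so their finitely presented normal subgroups of infinite index are free \cite{Bieri}. Refinements of his construction, such as \cite{HW,BO,Arenas}, also guarantee only finite generation of the kernel. Even free abelian quotients were only partly understood. Kropholler and Llosa Isenrich \cite{KL} obtained kernels of type $F_n$ and not $F_{n+1}$ with quotient $\Z^m$ for $n=2$ and all $m$, and Llosa Isenrich and Py \cite{LP2} did so for $m=2$ and all $n$. The range $m,n\geq 3$ is left as an open problem in \cite{KL}. We treat all $n$ and all possible quotients.

\begin{theorem}\label{thm:main}
Let $n\geq 1$ and let $Q$ be a group of type $F_{n+1}$. Then there is a short exact sequence $1\to N\to G\to Q\to 1$ such that:
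\begin{enumerate}
\item $G$ is a torsion-free hyperbolic subgroup of a right-angled Coxeter group, and is the fundamental group of a compact non-positively curved cube complex of dimension $n+1$;
\item $N$ is of type $F_n$;
\item if $Q$ is infinite, then $N$ is not of type $FP_{n+1}(\Q)$, and hence not of type $F_{n+1}$.
\end{enumerate}
\end{theorem}

The quotient of a group of type $F_{n+1}$ by a normal subgroup of type $F_n$ is of type $F_{n+1}$ \cite[Section 7.2]{Geo}. Thus the hypothesis on $Q$ cannot be weakened.

\begin{corollary}
For $n\geq 1$, a group is the quotient of a hyperbolic group by a normal subgroup of type $F_n$ if and only if it is of type $F_{n+1}$.
\end{corollary}

The case $Q=\Z^m$ solves the problem from \cite{KL}.

\begin{corollary}
For all $m,n\geq 1$ some hyperbolic group maps onto $\Z^m$ with kernel of type $F_n$ and not $F_{n+1}$.
\end{corollary}

The classical algorithmic consequences of Rips' theorem now extend to subgroups with arbitrarily high finiteness properties, and in particular to finitely presented subgroups.

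\begin{corollary}\label{cor:alg}
For every $n\geq 1$ there are a hyperbolic group $G$ and a normal subgroup $N$ of type $F_n$ such that the membership problem for $N$ in $G$ and the conjugacy problem in $N$ are unsolvable.
\end{corollary}

Our method needs $n$ to be finite. We do not know which groups are quotients of hyperbolic groups by normal subgroups that are of type $F_n$ for all $n$ at once.

The proof of Theorem \ref{thm:main} has two independent parts. The first is a probabilistic construction of hyperbolic cube complexes with highly connected links. They are convex subcomplexes of Davis complexes of non-hyperbolic Coxeter groups, and no hyperbolic manifolds are involved. Where Lodha \cite{Lodha} excludes $4$-cycles, we only exclude large complete bipartite graphs, and we destroy the remaining flats by cutting along randomly chosen hyperplanes. The second part encodes a finite complex $K$ with $\pi_1(K)=Q$ by a finite set of states and moves, in such a way that one can travel through $K$ even when a bounded number of moves is blocked. Letting the Coxeter generators act by these moves gives a map from a hyperbolic cube complex to $K$. Morse theory shows that up to dimension $n$ it behaves like a fibration with compact fibres. The use of states and moves on a Davis complex goes back to Jankiewicz, Norin and Wise \cite{JNW}, and systems of commuting local moves were studied by Abrams and Ghrist \cite{AG}. Other borrowed ideas are credited where they appear.

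\subsection*{Structure} Section \ref{sec:background} collects background and a connectivity criterion. The hyperbolic cube complexes are constructed in Section \ref{sec:hyp}, and the states and moves in Section \ref{sec:states}. In Section \ref{sec:proof} we combine the two and prove Theorem \ref{thm:main} and Corollary \ref{cor:alg}.

\section{Finiteness properties, flag complexes and Davis complexes}\label{sec:background}

A CW pair $(X,A)$ is \emph{$n$-connected} if for $0\leq k\leq n$ every map $(\D^k,\partial \D^k)\to (X,A)$ is homotopic relative to $\partial\D^k$ to a map into $A$. This property passes to covering spaces. It holds if $X$ is obtained from $A$ by successively attaching cones on $(n-1)$-connected complexes along their bases. If $(X,A)$ is $n$-connected, then up to homotopy $X$ is obtained from $A$ by attaching cells of dimension $>n$ \cite[Corollary 4.16]{Hatcher}. This gives the criterion that we will use.

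\begin{lemma}\label{lem:Fn}
If $X$ is a $K(N,1)$ and $(X,A)$ is $n$-connected for a finite subcomplex $A$, then $N$ is of type $F_n$.
\end{lemma}

The next lemma is a multipartite version of the common neighbour criterion for flag complexes; compare \cite{Kahle}. Every space is $(-2)$-connected, and $(-1)$-connected means non-empty.

\begin{lemma}\label{lem:conn}
Let $\Delta$ be a finite flag complex whose vertices are coloured with $m$ colours, with adjacent vertices coloured differently. Suppose that for each colour $i$, every (possibly empty) set of at most $m^2$ vertices of colours other than $i$ has a common neighbour of colour $i$. Then $\Delta$ is $(m-2)$-connected.
\end{lemma}

\begin{proof}
We use the following nerve theorem \cite[Theorem 10.6]{Bjorner}. Suppose that a simplicial complex is covered by subcomplexes such that for all $r\geq 1$ every non-empty intersection of $r$ of them is $(k-r+1)$-connected. Then it is $k$-connected if and only if the nerve of the cover is.

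The lemma is clear for $m\leq 1$. For $m\geq 2$, the closed stars of the vertices of the last colour are contractible and cover $\Delta$. For $2\leq r\leq m$, the intersection of $r$ such stars is the full subcomplex on the common neighbours of their centres. Since $(m-1)^2+r\leq m^2$, it satisfies the hypothesis with $m-1$ colours. By induction it is $(m-3)$-connected, and in particular non-empty. So the nerve theorem applies with $k=m-2$. Any $m$ or fewer vertices of the nerve span a simplex, so the nerve is $(m-2)$-connected.
\end{proof}

We recall some facts about right-angled Coxeter groups; see \cite{Davis}. For a finite simplicial graph $\Gamma$ with vertex set $S$, the group $W=W_\Gamma$ is generated by involutions $\alpha\in S$, subject to the relations that adjacent generators commute. A word in $S$ is reduced if and only if any two occurrences of the same letter $\alpha$ are separated by a letter that is neither equal nor adjacent to $\alpha$. Every torsion element is conjugate to the product of the vertices of a clique.

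The \emph{Davis complex} $\Sigma$ is a CAT(0) cube complex on which $W$ acts properly from the left. It has vertex set $W$ and a cube $w\langle T\rangle$ for each $w\in W$ and each clique $T$. We call $\alpha$ the \emph{generator} of the edge $\{w,w\alpha\}$ and of its dual hyperplane. Geodesic edge paths spell reduced words, and crossing hyperplanes have adjacent generators.

\section{Hyperbolic cube complexes with highly connected links}\label{sec:hyp}

\subsection{Statement of the construction}

Suppose that some hyperplanes of $\Sigma$ have been declared \emph{open}. An edge or an edge path is called open if it crosses only open hyperplanes. Let $Y\subseteq\Sigma$ be the full subcomplex on the vertices that are separated from $1$ by open hyperplanes only. Its vertex set is an intersection of half-spaces, so $Y$ is convex and hence CAT(0). The edges of $Y$ at a vertex of $Y$ are exactly the open edges at that vertex.

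\begin{proposition}\label{prop:hyp}
Let $\Lambda$ be a finite non-empty set with a reflexive and symmetric relation, called conflict, and let $t,M\geq 1$. Then there are a finite graph $\Gamma$ with vertex set $S$, a map $S\to\Lambda$, called type, a torsion-free normal subgroup $W_0$ of finite index in $W_\Gamma$, and a $W_0$-invariant set of open hyperplanes, with the following properties.
\begin{enumerate}
\item The types of adjacent generators do not conflict.
\item Let $T\subseteq S$ with $|T|\leq t$, and let $\lambda\in\Lambda$ conflict with no type occurring in $T$. Then at every vertex of $\Sigma$ there are at least $M$ open edges whose generators have type $\lambda$ and are adjacent to all elements of $T$.
\item For each $\lambda\in\Lambda$ there is an open path from $1$ to an element of $W_0$ which uses only generators of type $\lambda$, and uses one of them exactly once.
\item The complex $Y$ is Gromov hyperbolic.
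\end{enumerate}
\end{proposition}

The rest of this section proves Proposition \ref{prop:hyp}. We fix the constants
\[
a=t+3,\qquad \ell=2a^2+1,\qquad k=2a\ell+1,\qquad D=2a+2|\Lambda|,\qquad L=kD^2+2a\ell+1,
\]
and let $q$ be a sufficiently large power of $2$. It is essential that these constants do not depend on $q$. We will twice use Chernoff's inequality: a binomial random variable with mean $x$ is smaller than $x/2$ with probability at most $e^{-x/8}$.

\subsection{The defining graph}

Equip $\F_q^{2a}$ with a non-degenerate alternating form $\langle\cdot,\cdot\rangle$. For an element $\alpha=(u_\alpha,\lambda_\alpha)$ of $\F_q^{2a}\times\Lambda$ we call $u_\alpha$ its vector and $\lambda_\alpha$ its type. Our generators form a subspace evasive set, a device used by Pudl\'ak and R\"odl \cite{PR} to exclude complete bipartite subgraphs.

\begin{lemma}\label{lem:S}
For large $q$ there is a subset $S\subseteq\F_q^{2a}\times\Lambda$ such that:
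\begin{enumerate}
\item for every subspace $U$ of dimension at most $a$, fewer than $\ell$ elements of $S$ have their vector in $U$;
\item for every $\lambda\in\Lambda$ and every set of at most $t$ vectors, at least $q^2/2$ elements of $S$ have type $\lambda$ and a vector orthogonal to this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Include each pair in $S$ independently with probability $q^{-a-1}$. There are at most $q^{2a^2}$ subspaces of dimension $a$. So (1) fails with probability at most $q^{2a^2}(|\Lambda|/q)^\ell=|\Lambda|^\ell/q$. Each count in (2) is binomial with mean at least $q^{2a-t}q^{-a-1}=q^2$, and the number of such counts is polynomial in $q$. So the probability that (2) fails also tends to $0$.
\end{proof}

Fix such a set $S$. Two elements of $S$ are adjacent in $\Gamma$ if their vectors are orthogonal and their types do not conflict. Then Proposition \ref{prop:hyp}(1) holds. One of any two mutually orthogonal subspaces has dimension at most $a$. Therefore cliques of $\Gamma$ have fewer than $\ell$ vertices, and
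\begin{equation}\label{eq:join}
\text{if every element of $T_1$ is adjacent to every element of $T_2$, then $\min(|T_1|,|T_2|)<\ell$.}
\end{equation}

Call a word in $S$ \emph{small} if it is reduced, has length at most $L$, and involves at most $\ell$ different generators. The number of small words is at most $|S|^\ell(\ell+1)^L\leq Cq^{2a\ell}$, where $C$ does not depend on $q$.

\subsection{A finite quotient of polynomial size}

Let $\F=\F_{q^k}$. For large $q$ we can choose elements $c_\alpha\in\F$, $\alpha\in S$, in pairwise distinct cosets of the additive subgroup $\F_q$. Put $\chi_{\alpha\beta}=1$ if $\lambda_\alpha$ and $\lambda_\beta$ conflict, and $\chi_{\alpha\beta}=0$ otherwise. Define a symmetric matrix by
\[
b_{\alpha\beta}=\langle u_\alpha,u_\beta\rangle+\chi_{\alpha\beta}(c_\alpha+c_\beta)\in\F .
\]
As the characteristic is $2$, we have $b_{\alpha\beta}=0$ if and only if $\alpha$ and $\beta$ are equal or adjacent. The matrix $(\chi_{\alpha\beta})$ has rank at most $|\Lambda|$, so $(b_{\alpha\beta})$ has rank at most $D$. Hence there are vectors $v_\alpha\in\F^D$ and linear forms $f_\alpha$ on $\F^D$ with $f_\alpha(v_\beta)=b_{\alpha\beta}$.

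For parameters $z_\alpha$, $\alpha\in S$, consider the linear maps
\[
g_\alpha(x)=x+z_\alpha f_\alpha(x)v_\alpha .
\]
They satisfy $g_\alpha^2=1$. If $\alpha$ and $\beta$ are equal or adjacent, then $g_\alpha$ and $g_\beta$ commute and $g_\beta v_\alpha=v_\alpha$. We thus obtain a representation of $W$, which is an analogue in characteristic $2$ of the Tits representation.

\begin{lemma}\label{lem:poly}
Let $\alpha_0\alpha_1\cdots\alpha_m$ be a reduced word with $m\geq 1$ and $\alpha_0=\alpha_m=\alpha$. Then
\[
P=f_\alpha(g_{\alpha_1}\cdots g_{\alpha_{m-1}}v_\alpha)
\]
is a non-zero polynomial of degree less than $m$ in the variables $z_\beta$.
\end{lemma}

\begin{proof}
A \emph{chain} from $i$ to $j$ is a sequence of positions $i=i_0<\dots<i_r=j$, with $r\geq 1$, such that the letters at consecutive positions of the sequence are neither equal nor adjacent. Its \emph{monomial} is the product of the variables $z_{\alpha_{i_s}}$ for $0<s<r$. Expanding the product shows that $P$ is a sum over all chains from $0$ to $m$. Each chain contributes its monomial with the non-zero coefficient $\prod_{s=1}^r b_{\alpha_{i_{s-1}}\alpha_{i_s}}$.

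Write $i\prec j$ if there is a chain from $i$ to $j$. This relation is transitive. Since the word is reduced, $i\prec j$ whenever $i<j$ and $\alpha_i=\alpha_j$. In particular $0\prec m$. Order the variables, and order monomials lexicographically. It suffices to show that for $i\prec j$ exactly one chain from $i$ to $j$ has the largest monomial.

We induct on $j-i$. The interior positions of every chain from $i$ to $j$ lie in $I=\{l\mid i\prec l\prec j\}$. If $I$ is empty, there is only one chain. Otherwise let $z_\beta$ be the largest variable whose letter occurs at a position in $I$, and let $l_1<\dots<l_s$ be the positions in $I$ at which it occurs. Then $i\prec l_1\prec\dots\prec l_s\prec j$. So the maximal exponent of $z_\beta$ is $s$, and it is attained exactly by the chains through all of $l_1,\dots,l_s$. Such a chain has the largest monomial if and only if each of its $s+1$ segments does. By induction this determines it uniquely.
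\end{proof}

We now specialise the parameters at random, as is done for the girth of random Cayley graphs in \cite{GHSSV}. A non-zero polynomial of degree at most $L$ vanishes on at most the proportion $L/q^k$ of $\F^S$. Since $Cq^{2a\ell}\cdot L/q^k=CL/q<1$ for large $q$, we can choose values $z_\alpha\in\F$ at which the polynomial $P$ is non-zero for every small word as in Lemma \ref{lem:poly}. Let $\rho\colon W\to GL_D(\F)$ be the resulting representation and put $W_0=\ker(\rho)$. Then $|\rho(W)|\leq q^{kD^2}$. Because $f_\alpha(v_\alpha)=0$, we have
\begin{equation}\label{eq:move}
\rho(w)v_\alpha\neq v_\alpha\quad\text{whenever $\alpha w\alpha$ is a small word.}
\end{equation}

To see that $W_0$ is torsion-free, let $w$ be the product of the vertices of a non-empty clique. Choose a vertex $\beta$ of the clique and a generator $\alpha\neq\beta$ of the same type. Then $\alpha$ is not adjacent to $\beta$, so $\alpha w\alpha$ is a small word, and $\rho(w)\neq 1$ by \eqref{eq:move}.

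\subsection{Proof of Proposition \ref{prop:hyp}}

Give the edge $\{w,w\alpha\}$ the \emph{label}
\[
(\alpha,\rho(w)v_\alpha)\in S\times\F^D .
\]
Recall that $g_\beta v_\alpha=v_\alpha$ when $\beta$ is equal or adjacent to $\alpha$. So the label is well defined and agrees on opposite sides of squares. It is therefore a $W_0$-invariant function of the dual hyperplane. Declare each element of $S\times \F^D$ open independently with probability $1/q$, and call a hyperplane open if its label is.

\begin{lemma}\label{lem:open}
With probability tending to $1$ as $q\to\infty$, the following hold:
\begin{enumerate}
\item the assertion of Proposition \ref{prop:hyp}(2) is true with $q/4$ in place of $M$;
\item no open path in $\Sigma$ spells a small word of length $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For given $T$ and $\lambda$, Lemma \ref{lem:S}(2) provides at least $q^2/2$ suitable generators. Their edges at a vertex $w$ have distinct labels. So fewer than $q/4$ of them are open with probability at most $e^{-q/16}$. This event depends only on $T$, $\lambda$ and $\rho(w)$, for which there are polynomially many choices. This proves (1).

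The $L$ edges of a path spelling a small word of length $L$ have distinct labels. This is clear for edges with different generators, and it follows from \eqref{eq:move} for edges with the same generator. So the path is open with probability $q^{-L}$. Its labels depend only on the word and on the image under $\rho$ of the initial vertex. Hence (2) fails with probability at most $q^{kD^2}\cdot Cq^{2a\ell}\cdot q^{-L}=C/q$.
\end{proof}

Fix a large $q\geq 4M$ and a set of open labels as in Lemma \ref{lem:open}. It remains to verify parts (3) and (4) of the proposition.

For (3), consider open paths from $1$ which spell $L$ distinct generators of type $\lambda$. By Lemma \ref{lem:open}(1) with $T=\emptyset$, at least $(q/4-L)^L/L!$ different sets of generators occur. For large $q$ this exceeds $q^{kD^2}$. So two such paths spell words $w_1$ and $w_2$ with different sets of letters and with $\rho(w_1)=\rho(w_2)$. The path from $1$ spelling $w_1w_2^{-1}$ ends in $W_0$, is open by $W_0$-invariance, and uses some generator exactly once.

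For (4) we verify the four point condition for the combinatorial metric $d$ on $Y$. This is the usual argument that bounded grids imply hyperbolicity; see \cite{Genevois}. Let $x_1,\dots,x_4$ be vertices of $Y$. For $\{i,j,l\}=\{2,3,4\}$, let $\mathcal H_i$ be the set of hyperplanes separating $\{x_1,x_i\}$ from $\{x_j,x_l\}$. Counting hyperplanes shows that
\[
d(x_1,x_i)+d(x_j,x_l)+2|\mathcal H_i|
\]
does not depend on $i$. A shortest edge path between the convex hulls of $\{x_1,x_i\}$ and $\{x_j,x_l\}$ lies in $Y$ and crosses exactly the hyperplanes in $\mathcal H_i$. So if $|\mathcal H_i|\geq L$, then more than $\ell$ generators occur in $\mathcal H_i$, by Lemma \ref{lem:open}(2). For $i\neq j$, every hyperplane in $\mathcal H_i$ crosses every hyperplane in $\mathcal H_j$. By \eqref{eq:join}, at most one of the three sets $\mathcal H_i$ therefore has $L$ or more elements. Thus the two largest of the three sums $d(x_1,x_i)+d(x_j,x_l)$ differ by less than $2L$, and $Y$ is hyperbolic. \qed

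\section{States and moves over a finite complex}\label{sec:states}

From now on we fix $n\geq 1$ and a group $Q$ of type $F_{n+1}$, and put $t=(n+1)^2$. A finite $(n+1)$-skeleton of a $K(Q,1)$ is homotopy equivalent to a finite flag complex $K$. Thus $\pi_1(K)=Q$ and the universal cover $\widetilde K$ is $n$-connected. Let $V$ be the vertex set of $K$, let $\nu=|V|$, and fix $v_0\in V$. Two vertices of $K$ are \emph{compatible} if they are equal or adjacent.

We will describe a position in $K$ by a long list of vertices, almost all of which lie in one simplex. Allowing a few exceptions makes it possible to travel through $K$ while some entries of the list are left behind. The main task is to bound the number of exceptions by rules which each involve only a few entries.

\subsection{Definition of states and moves}

Put
\[
\eta=\frac1{8\nu^2},\qquad \mu=\frac\eta4,\qquad \theta=\frac\mu\nu,\qquad \xi=\frac{\theta^2}8,\qquad \varepsilon=\frac{\xi}{8\nu},\qquad B=6(t+1).
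\]
By \cite{LPS} there is an integer $d$ for which there exist arbitrarily large connected $d$-regular simple graphs whose eigenvalues other than $d$ have absolute value at most $\varepsilon d$. Fix such a graph with $R$ vertices, which we call \emph{sites}. We take $R$ so large that
\begin{equation}\label{eq:R}
\frac{\theta R}2\geq n+1,\qquad \frac{\xi R}{4\nu}>t(d+1),\qquad \kappa:=\frac{\eta dR}{2B}\geq d .
\end{equation}
For sets of sites $U,U'$, let $e(U,U')$ be the number of adjacent pairs in $U\times U'$. The expander mixing lemma \cite[Lemma 2.5]{HLW} gives
\begin{equation}\label{eq:mix}
\left|e(U,U')-\frac{d|U||U'|}{R}\right|\leq\varepsilon dR .
\end{equation}

Let $p$ be a map from the sites to $V$. An edge between two sites is \emph{bad} if the values of $p$ at its ends are incompatible. The \emph{energy} $E(p)$ is the number of bad edges. By \eqref{eq:mix},
\begin{equation}\label{eq:compat}
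\text{if two incompatible values are each taken at $\geq xR$ sites, then $E(p)\geq (x^2-\varepsilon)dR$.}
\end{equation}

\begin{definition}
A \emph{state} is a pair $\omega=(p,b)$, with $p$ as above and $b\in\Z^B$, such that $|b_l|\leq 2\kappa$ for all $l$ and $\sum_l b_l=E(p)$. We call the $b_l$ \emph{counters}. The finite set of states is denoted by $\Omega$. The \emph{base state} $\omega_0$ has $p\equiv v_0$ and $b=0$.
\end{definition}

Every state satisfies $E\leq 2\kappa B=\eta dR$. The counters enforce this global bound by local rules. They play the role of the demons in Creutz's microcanonical algorithm \cite{Creutz}.

\begin{definition}
Let $r$ be a site, let $1\leq l\leq B$, and let $v,v'\in V$ be distinct. The \emph{move} $(r,l,\{v,v'\})$ is the following involution of $\Omega$. If $p(r)\in\{v,v'\}$, it replaces $p(r)$ by the other one of these two values and adds the resulting change of energy to $b_l$, provided that $b_l$ stays in $[-2\kappa,2\kappa]$. In all other cases it fixes the state.

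Two moves \emph{conflict} if they use the same counter, or if their sites are equal or adjacent. We also include a \emph{trivial move}, which fixes every state and conflicts with no move, not even itself. The set of all moves is denoted by $J$.
\end{definition}

We write $\omega j$ for the image of $\omega$ under the move $j$. A move reads only its counter and the values at its site and at the neighbouring sites. Hence moves which do not conflict commute.

\subsection{Height functions}

Call $h\colon\Omega\to\R$ a \emph{height function} if
\[
h(\omega j'j)-h(\omega j')=h(\omega j)-h(\omega)
\]
for all states $\omega$ and all non-conflicting moves $j,j'$. We say that $h$ is \emph{flexible} at $\omega$ if, given any set of at most $t$ moves, there is a move $j$ which conflicts with none of them and satisfies $h(\omega j)<h(\omega)$.

For a non-empty simplex $\tau$ of $K$, let $o_\tau(\omega)$ be the number of sites whose value is not a vertex of $\tau$. The functions $E$ and $o_\tau$ are height functions, and so are their sums. Every bad edge has an end with value outside $\tau$, so
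\begin{equation}\label{eq:Eo}
E\leq d\,o_\tau .
\end{equation}

\begin{lemma}\label{lem:flex}
Let $\omega=(p,b)$ be a state.
\begin{enumerate}
\item If $E(\omega)>\xi dR$, then $E$ is flexible at $\omega$.
\item Let $\tau'\subseteq\tau$ be non-empty simplices. If $o_\tau(\omega)\leq\mu R$ and $o_{\tau'}(\omega)>\xi R$, then $o_\tau+o_{\tau'}$ is flexible at $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
A set of at most $t$ moves rules out at most $t(d+1)$ sites and at most $t$ counters. So it suffices to find more than $t(d+1)$ sites at which a change of value lowers the height, and for each such change more than $t$ counters that can absorb the change of energy. This change lies in $[-d,d]\subseteq[-\kappa,\kappa]$.

We begin with the counters. If $y$ of them are smaller than $-\kappa$, then $0\leq E\leq-\kappa y+2\kappa(B-y)$, so $y\leq 2B/3$. Hence more than $t$ counters can always absorb a decrease. Suppose in addition that $E\leq\mu dR=\kappa B/2$. If $y$ counters are larger than $\kappa$, then $\kappa y-2\kappa(B-y)\leq\kappa B/2$, so $y\leq 5B/6$. In this case more than $t$ counters can absorb an increase.

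In (2) we have $E\leq\mu dR$ by \eqref{eq:Eo}. At each of the more than $\xi R$ sites with value outside $\tau'$, changing the value to a vertex of $\tau'$ lowers $o_\tau+o_{\tau'}$. By \eqref{eq:R} this proves (2).

The proof of (1) is modelled on the decoding of expander codes \cite{SS}. Let $v$ be a most frequent value of $p$ and put $U=p^{-1}(v)$, so that $|U|\geq R/\nu$. Let $T$ be the set of sites whose value is incompatible with $v$. Changing the value at a site $r$ to $v$ changes the energy by
\[
\delta_r=\#\{\text{neighbours of $r$ in $T$}\}-\#\{\text{bad edges at $r$}\}\geq -d .
\]
If $d|T|\leq E$, then $\sum_r\delta_r=d|T|-2E<-\xi dR$. Otherwise $|T|>\xi R$. All edges between $T$ and $U$ are bad, so $e(T,U)\leq\eta dR$, and \eqref{eq:mix} yields $|T|\leq\nu(\eta+\varepsilon)R\leq R/(2\nu)$. Using \eqref{eq:mix} again, we obtain
\[
\sum_{r\in T}\delta_r\leq e(T,T)-e(T,U)\leq\frac{d|T|}{R}\bigl(|T|-|U|\bigr)+2\varepsilon dR\leq-\frac{\xi dR}{4\nu}.
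\]
In both cases at least $\xi R/(4\nu)>t(d+1)$ sites have $\delta_r<0$. This proves (1).
\end{proof}

\section{Normal subgroups with prescribed quotient}\label{sec:proof}

\subsection{Definition of the hyperbolic group}

Let $\Lambda=\{0,\dots,n\}\times J$. Two elements $(i,j)$ and $(i',j')$ conflict if $i=i'$ or if the moves $j$ and $j'$ conflict. Apply Proposition \ref{prop:hyp} with $t=(n+1)^2$ and $M=2n+3$. We say that a generator of type $(i,j)$ has \emph{colour} $i$ and \emph{move} $j$. Adjacent generators have different colours, so $\dim Y\leq n+1$.

For each $j\in J$ choose a path $\gamma_j$ of type $(0,j)$ as in Proposition \ref{prop:hyp}(3). If its length is even, choose one generator that it uses exactly once, and call this generator \emph{idle}. Let idle generators act trivially on $\Omega$, and let all other generators act by their moves. Adjacent generators act by commuting involutions, so this defines a right action of $W$ on $\Omega$. Each type has at most one idle generator. The path $\gamma_j$ has an odd number of non-idle letters, so its word acts on $\Omega$ as $j$.

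The \emph{state} of a vertex $w$ of $Y$ is $\omega_0w$. We define
\[
G=\{g\in W_0\mid gY=Y,\ \omega_0g=\omega_0\},\qquad X=G\backslash Y .
\]
The action of $G$ preserves the states of vertices and the generators of edges. An element of $W_0$ that maps some vertex of $Y$ into $Y$ preserves $Y$, because the set of open hyperplanes is $W_0$-invariant. So two vertices of $Y$ with the same state and the same image in $W/W_0$ lie in the same $G$-orbit. Hence $X$ is compact. Since $W_0$ is torsion-free, $G$ acts freely and every cube of $Y$ embeds in $X$. Thus $X$ is a compact non-positively curved cube complex, and $G=\pi_1(X)$ is hyperbolic by Proposition \ref{prop:hyp}(4).

\subsection{The homomorphism onto $Q$}

For each state $\omega$ choose a most frequent value $v(\omega)\in V$. The states at two vertices of a cube of $X$ differ at no more than $n+1$ sites. So, by \eqref{eq:R}, each of the values $v(\omega)$ arising from the vertices of a cube is taken at $\geq R/(2\nu)$ sites by every state of that cube. Since $1/(4\nu^2)-\varepsilon>\eta$, these values are pairwise compatible by \eqref{eq:compat}. As $K$ is flag, they span a simplex. We can therefore define a continuous map
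\[
\phi\colon X\to K
\]
by sending a vertex with state $\omega$ to $v(\omega)$ and extending to each cube by multilinear interpolation.

\begin{lemma}\label{lem:onto}
The homomorphism $\phi_*\colon G\to Q$ is surjective.
\end{lemma}

\begin{proof}
Let $[v,v']$ be an edge of $K$. Start from the state with $p\equiv v$ and $b=0$, and apply the move $(r,1,\{v,v'\})$ once for each site $r$. The energy remains $0$ throughout, and we arrive at the state with $p\equiv v'$ and $b=0$. In this way an edge loop at $v_0$ gives a sequence of moves leading from $\omega_0$ to itself.

Replace each move $j$ in this sequence by the word of $\gamma_j$. The resulting path from $1$ is a concatenation of $W_0$-translates of the paths $\gamma_j$. So it lies in $Y$ and ends at an element of $W_0$ with state $\omega_0$, that is, at an element of $G$. Along the part of the path corresponding to $[v,v']$, only the values $v$ and $v'$ occur. Hence $\phi$ maps this part to a path from $v$ to $v'$ inside $[v,v']$. The image of the whole path is thus homotopic to the given loop.
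\end{proof}

Put $N=\ker(\phi_*)$, and let $\widehat X\subseteq X\times\widetilde K$ be the pullback of the covering $\widetilde K\to K$ along $\phi$. By Lemma \ref{lem:onto} it is connected, so it is a $K(N,1)$.

\subsection{Morse theory}

For $\Omega'\subseteq\Omega$, let $X(\Omega')$ be the union of the cubes of $X$ all of whose vertices have their state in $\Omega'$. We compare such subcomplexes using Bestvina--Brady Morse theory \cite{BB}, allowing horizontal cubes as in the work of Bux and Gonzalez \cite{BG}.

\begin{lemma}\label{lem:morse}
Let $h$ be a height function and let $\Omega_1\subseteq\Omega_2\subseteq\Omega$. Assume, for $i=1,2$, that $\omega\in\Omega_i$ and $h(\omega j)\leq h(\omega)$ imply $\omega j\in\Omega_i$. If $h$ is flexible at every state in $\Omega_2\setminus\Omega_1$, then the pair $(X(\Omega_2),X(\Omega_1))$ is $n$-connected.
\end{lemma}

\begin{proof}
View $h$ as a function on the vertices of $X$. The moves of different generators of a cube do not conflict, so $h$ extends affinely to each cube. The \emph{top face} of a cube is the face on which $h$ is maximal. By assumption, a cube lies in $X(\Omega_i)$ as soon as one vertex of its top face does. We can therefore build $X(\Omega_2)$ from $X(\Omega_1)$ as follows. List the cubes $c$ of $X(\Omega_2)$ on which $h$ is constant and which are not in $X(\Omega_1)$, ordered first by height and then by dimension. For each $c$ in turn, attach all cubes with top face $c$.

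Let $c$ have dimension $k$ and let $x$ be a vertex of $c$. Its state $\omega$ lies in $\Omega_2\setminus\Omega_1$. Consider the edges at $x$ along which $h$ strictly decreases and whose generators are adjacent to all generators of $c$. Let $\Delta$ be the full subcomplex of the link of $x$ spanned by these edges. The cubes with top face $c$ form a copy of $c\times\mathrm{Cone}(\Delta)$, attached along
\[
(\partial c\times\mathrm{Cone}(\Delta))\cup(c\times\Delta)\cong S^{k-1}*\Delta .
\]
So it suffices to show that this join is $(n-1)$-connected. This holds if $\Delta$ is $(n-k-1)$-connected.

The flag complex $\Delta$ is coloured by the $m=n+1-k$ colours that do not occur in $c$. Let $i$ be one of them, and take at most $m^2$ vertices of $\Delta$ of other colours. Let $T$ consist of their generators and the generators of $c$. Then $|T|\leq m^2+k\leq t$. By flexibility there is a move $j$ with $h(\omega j)<h(\omega)$ that conflicts with the move of no element of $T$. Proposition \ref{prop:hyp}(2) gives at least two edges at $x$ whose generators have type $(i,j)$ and are adjacent to all of $T$. One of these generators is not idle. It gives a vertex of $\Delta$ of colour $i$ adjacent to the chosen vertices. By Lemma \ref{lem:conn}, $\Delta$ is $(m-2)$-connected, as required.
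\end{proof}

For a non-empty simplex $\tau$ of $K$ we put
\[
X_\tau=X(\{o_\tau\leq\mu R\}),\qquad X_\low=X(\{E\leq\xi dR\}),\qquad A=X(\{o_{v_0}\leq\xi R\}).
\]
We have $A\subseteq X_\low$ by \eqref{eq:Eo}. Since $\mu<1/\nu$, we also have $\phi(X_\tau)\subseteq\tau$.

\begin{corollary}\label{cor:pairs}
The pairs $(X,X_\low)$ and $(X_{v_0},A)$ are $n$-connected. So is $(X_\tau,X_{\tau'})$ for all non-empty simplices $\tau'\subseteq\tau$.
\end{corollary}

\begin{proof}
Apply Lemmas \ref{lem:flex} and \ref{lem:morse} with the height functions $E$, $2o_{v_0}$ and $o_\tau+o_{\tau'}$, respectively. For the last one, note that a move changes at most one value and that $\tau'\subseteq\tau$. So a move which does not increase $o_\tau+o_{\tau'}$ increases neither summand.
\end{proof}

\begin{lemma}\label{lem:sigma}
There is an inclusion-preserving map $\sigma$ from the cubes of $X_\low$ to the non-empty simplices of $K$ such that $c\subseteq X_{\sigma(c)}$ for all $c$, and $\sigma(c)=v_0$ for $c\subseteq A$.
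\end{lemma}

\begin{proof}
Let $\sigma(c)$ be the set of values that are taken at more than $\theta R$ sites by the state of some vertex of $c$. It is non-empty because $\theta<1/\nu$. By \eqref{eq:R}, every state of $c$ takes each of these values at $\geq\theta R/2$ sites. Since $\theta^2/4-\varepsilon>\xi$, they span a simplex by \eqref{eq:compat}. Every state of $c$ satisfies $o_{\sigma(c)}\leq\nu\theta R=\mu R$, so $c\subseteq X_{\sigma(c)}$. The last assertion holds because $\xi\leq\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first lift the preceding objects to $\widehat X$. Fix a vertex $\tilde v_0\in\widetilde K$ over $v_0$. Put $\widehat A=A\times\{\tilde v_0\}$, and let $\widehat X_\low$ be the full preimage of $X_\low$. For a simplex $\tau$ of $\widetilde K$ with image $\bar\tau$ in $K$, put
\[
\widehat X_\tau=\widehat X\cap(X_{\bar\tau}\times\tau).
\]
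Since $\phi(X_{\bar\tau})\subseteq\bar\tau$, this complex projects isomorphically onto $X_{\bar\tau}$. By Corollary \ref{cor:pairs}, the pairs
\begin{equation}\label{eq:pairs}
(\widehat X,\widehat X_\low),\qquad(\widehat X_{\tilde v_0},\widehat A),\qquad(\widehat X_\tau,\widehat X_{\tau'})\ \text{ for }\tau'\subseteq\tau
\end{equation}
are $n$-connected. Let $c$ be a cube of $\widehat X_\low$ with image $\bar c$ in $X$. The image of $c$ in $\widetilde K$ lies in a unique lift of $\sigma(\bar c)$, which we denote by $\sigma(c)$. This assignment preserves inclusions and satisfies $c\subseteq\widehat X_{\sigma(c)}$. It takes the value $\tilde v_0$ on the cubes of $\widehat A$.

\begin{proposition}\label{prop:core}
The pair $(\widehat X,\widehat A)$ is $n$-connected.
\end{proposition}

\begin{proof}
Let $\D$ be a disc of dimension at most $n$ and let $f\colon(\D,\partial\D)\to(\widehat X,\widehat A)$. It suffices to deform $f$ into $\widehat A$ through maps of pairs. We do so by lifting a null-homotopy from $\widetilde K$.

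Given a triangulation of $\D$, a \emph{carrier} is an inclusion-preserving map $\Phi$ from its simplices to the non-empty simplices of $\widetilde K$ which takes the value $\tilde v_0$ on $\partial\D$. It \emph{carries} $f$ if $f(e)\subseteq\widehat X_{\Phi(e)}$ for all simplices $e$. Write $\Phi'\leq\Phi$ if $\Phi'(e)\subseteq\Phi(e)$ for all $e$. In this situation every map carried by $\Phi'$ is carried by $\Phi$.

Conversely, a map $f$ carried by $\Phi$ is homotopic relative to $\partial\D$ to a map carried by $\Phi'$. To see this, we construct a homotopy $H$, stationary on $\partial\D$, by induction on the dimension of $e$, subject to
\[
H(e\times[0,1])\subseteq\widehat X_{\Phi(e)},\qquad H(e\times\{1\})\subseteq\widehat X_{\Phi'(e)} .
\]
In the inductive step $H$ is already defined on the disc $(e\times\{0\})\cup(\partial e\times[0,1])$. It maps this disc to $\widehat X_{\Phi(e)}$ and its boundary to $\widehat X_{\Phi'(e)}$. So the required extension exists by \eqref{eq:pairs}. Thus, up to homotopy, we may replace a carrier of $f$ by any comparable carrier.

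By \eqref{eq:pairs} and simplicial approximation, we may assume that $f$ is a simplicial map to the barycentric subdivision of $\widehat X_\low$. Let $c(e)$ be the smallest cube containing $f(e)$. Then $\Phi(e)=\sigma(c(e))$ carries $f$. Choosing a vertex $s(z)\in\Phi(z)$ for each vertex $z$ of $\D$ defines a simplicial map $s\colon(\D,\partial\D)\to(\widetilde K,\tilde v_0)$ with $s(e)\subseteq\Phi(e)$ for all $e$.

Since $\widetilde K$ is $n$-connected, $s$ is homotopic relative to $\partial\D$ to the constant map $\tilde v_0$. Homotopic maps from a finite simplicial pair have simplicial approximations in the same contiguity class after sufficiently many subdivisions \cite[Section 3.5]{Spanier}. So on a subdivision of $\D$ there are simplicial maps
\[
s_0,\dots,s_m\colon(\D,\partial\D)\to(\widetilde K,\tilde v_0)
\]
such that $s_0$ approximates $s$, the map $s_m$ is constant with value $\tilde v_0$, and $s_i(e)\cup s_{i+1}(e)$ spans a simplex $\Phi_i(e)$ for all $i$ and $e$. Transfer $\Phi$ to the subdivision by giving each new simplex the value of the smallest old simplex containing it. It still carries $f$. Viewing the $s_i$ as carriers, we have
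\[
\Phi\geq s_0\leq\Phi_0\geq s_1\leq\Phi_1\geq\dots\geq s_m .
\]
Hence $f$ is homotopic relative to $\partial\D$ to a map into $\widehat X_{\tilde v_0}$. By \eqref{eq:pairs} it can then be deformed into $\widehat A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:onto} gives the exact sequence. The complex $\widehat A$ is finite, so $N$ is of type $F_n$ by Proposition \ref{prop:core} and Lemma \ref{lem:Fn}. This proves (2). We have also verified (1), except that we only know $\dim X\leq n+1$ so far.

Consider the union of the cubes of $X$ all of whose generators have the trivial move. Let $Z$ be its component containing the image of the vertex $1$. By Proposition \ref{prop:hyp}(2), every cube of $Z$ of dimension $k\leq n$ is a face of at least $2n+3$ cubes of $Z$ of dimension $k+1$. In particular $\dim X=n+1$. An $(n+1)$-cube has only $2n+2$ faces of dimension $n$. So $Z$ has more $(n+1)$-cubes than $n$-cubes, and therefore supports a non-zero rational $(n+1)$-cycle.

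All vertices of $Z$ have state $\omega_0$, so $\phi(Z)=v_0$. Hence $\widehat X$ contains the pairwise disjoint copies $Z\times\{g\tilde v_0\}$, $g\in Q$. As $\widehat X$ has no cells of dimension $n+2$, the cycles in these copies are linearly independent in $H_{n+1}(\widehat X;\Q)=H_{n+1}(N;\Q)$. If $Q$ is infinite, this space is thus infinite-dimensional, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Collins and Miller \cite{CM} constructed a group $Q$ with unsolvable word problem and a finite two-dimensional classifying space. Apply Theorem \ref{thm:main} to $Q$. The rest is the standard argument for Rips' groups. A solution to the membership problem for $N$ in $G$ would solve the word problem in $Q$.

By Theorem \ref{thm:main}(3) there is a non-trivial element $x\in N$. Its centraliser in the torsion-free hyperbolic group $G$ is cyclic, and lies in $N$ because $Q$ is torsion-free. So $gxg^{-1}$ is conjugate to $x$ in $N$ if and only if $g\in N$. Given a word for $g$, we can write $gxg^{-1}$ in the generators of $N$, using the finitely many formulas that describe conjugation by the generators of $G$ and their inverses. A solution to the conjugacy problem in $N$ would therefore solve the membership problem.
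\end{proof}

\end{document}
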